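# The stable homology of homeomorphism groups of 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Madsen–Weiss theorem for topological 4-manifolds. After stabilising by connected sum with $S^2\times S^2$, their moduli spaces have the homology of the infinite loop space of a Thom spectrum over $B\mathrm{Top}(4)$. On the way we show that smoothing theory for families of 4-manifolds holds stably, in homology. We also determine the homotopy type of the topological cobordism category in dimension 4, the case left open by Gomez-Lopez and Kupers.

## 1. Introduction

Let $W$ be a compact connected topological 4-manifold with nonempty boundary, and put $W_g=W\#g(S^2\times S^2)$. For a tangential structure $\xi\colon B\to B\mathrm{Top}(4)$, let $MT\xi$ be the Thom spectrum of $-\xi$. A map is *acyclic* if it is a homology isomorphism for every local coefficient system on its target.

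### Previous results

The stable homology of moduli spaces of *smooth* manifolds was computed by Madsen and Weiss [MW] for surfaces, and by Galatius and Randal-Williams [GRW] in every even dimension, including 4.

For topological manifolds, Kupers [Ku] proved homological stability in even dimensions at least 6. Gomez-Lopez and Kupers [GK] extended the theorem of [GMTW] on cobordism categories to topological $d$-manifolds for $d\ne4$. They remark that their argument would need a parametrised stable smoothing theory to cover $d=4$.

In dimension 4 only partial information was available.

- The stable classification [Kr] and stable smoothing [LS], [FQ, §8.6] of single manifolds are known. These concern $H_0$ of the moduli spaces.
- The mapping class groups of closed simply connected manifolds are known [Q].
- Lin and Xie [LX] used [GRW] to find a nonzero stable class in $H^3(B\mathrm{Homeo};\mathbb Q)$ which vanishes on smooth bundles.
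- Konno and Lin [KL] showed that, before stabilisation, smoothing theory fails in every homological degree.

To my knowledge, the full stable homology had not been determined for any topological 4-manifold.

### New results

Let $B\mathrm{TopSpin}(4)$ be the 2-connected cover of $B\mathrm{Top}(4)$. We use the following hypothesis on $\xi$, and its analogue for a vector bundle $\theta\colon B\to BO(4)$.

**(S)** $B$ is connected, and a map $B\mathrm{TopSpin}(4)\to B$ over $B\mathrm{Top}(4)$ is given.

**(S′)** $B$ is connected, and a map $B\mathrm{Spin}(4)\to B$ over $BO(4)$ is given.

Under either hypothesis, a structure $\ell$ on $W$ extends to a structure $\ell_g$ on $W_g$ (§2.3). Let $\mathcal M^\xi(W,\ell)$ be the component of $\ell$ in the homotopy orbits of $\mathrm{Homeo}_\partial(W)$ acting on the space of $\xi$-structures that agree with $\ell$ near $\partial W$.

**Theorem A.** *Suppose that $\xi$ satisfies (S) and that $\ell\colon W\to B$ is 2-connected. Then the Pontryagin–Thom map*
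$$\operatorname{hocolim}_g\mathcal M^\xi(W_g,\ell_g)\longrightarrow\Omega^\infty_0MT\xi$$
*is acyclic.*

There is no condition on $\pi_1W$, and $W$ need not be orientable or smoothable.

**Corollary.** *Suppose that $(W,\partial W)$ is 1-connected. Let $W\to B\xrightarrow{\xi}B\mathrm{Top}(4)$ be the Moore–Postnikov factorisation of the tangent map in which $W\to B$ is 2-connected and the fibre of $\xi$ is a 1-type. Then there is an acyclic map*
$$\operatorname{hocolim}_gB\mathrm{Homeo}_\partial(W_g)\longrightarrow\Omega^\infty_0MT\xi .$$
*If moreover $W$ is simply connected, then $B$ is $B\mathrm{TopSpin}(4)$ or $B\mathrm{STop}(4)$ according as $W$ is spin or not. In both cases $\operatorname{colim}_gH_*(B\mathrm{Homeo}_\partial(W_g);\mathbb Q)$ is the free graded-commutative algebra on the vector spaces $H_{k+4}(B\mathrm{STop}(4);\mathbb Q)$, placed in degree $k>0$.*

Let $P$ be a nonempty closed 3-manifold with a $\xi$-structure on its collar. Write $\mathcal N^\xi(P)$ for the moduli space of all compact topological $\xi$-manifolds $W$ with boundary $P$ for which $W\to B$ is 2-connected. For a vector bundle $\theta$, write $\mathcal N^\theta_{\rm sm}(P)$ for the smooth version. A subscript $\infty$ denotes the telescope of stabilisation by $S^2\times S^2$.

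**Theorem B (stable smoothing theory).** *Suppose that $\theta$ satisfies (S′) and that $\mathcal N^\theta(P)\neq\emptyset$. Then*
$$j\colon\mathcal N^\theta_{\rm sm}(P)_\infty\to\mathcal N^\theta(P)_\infty$$
*is a homology isomorphism for every coefficient system pulled back along the Pontryagin–Thom map $\alpha\colon\mathcal N^\theta(P)_\infty\to\Omega^\infty MT\theta$. Moreover $\alpha$ is acyclic.*

**Theorem C.** *For every 4-dimensional tangential structure $\xi$, the topological cobordism category of [GK] satisfies $B\mathrm{Cob}^{\mathrm{Top},\xi}(4)\simeq\Omega^{\infty-1}MT\xi$.*

Theorems A and B concern the limit $g\to\infty$. We do not prove a stability range, which is a separate open problem [Ko].

### Method

Nguyen [N] identified the infinite loop structure on the smooth cobordism category as follows. He applies a theorem that is natural in the tangential structure to a whole *diagram* of structures, the sums $\theta\sqcup\dots\sqcup\theta$. He then assembles the resulting Thom spectra by comparing wedges with products.

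Our argument resembles his, with a different diagram: the fibre powers over $B$ of $B\times_{B\mathrm{Top}(4)}BO(4)$. Each term is a vector bundle, although the maps between the terms are not all linear. Theorem B applies to each term, and a comparison of wedges with products lets us pass to the realisation (§5). A different resolution of tangential structures is used in [GK].

To prove Theorem B, we smooth a family away from a small disc (§3). The smoothing near the disc may be exotic. We cut it off along smooth 3-manifolds that exist only locally in the base, and use [GRW] to show that stable homology does not depend on the cut (§4). The proof of Theorem C (§6) is short and independent of §§3–5.

## 2. Set-up

### 2.1 Structures

A *family* is a topological submersion $E\to S$ with 4-dimensional fibres. Manifolds with boundary carry the germ of a two-sided collar.

A *$\xi$-structure* is a microbundle map from the vertical tangent microbundle to the $\mathbb R^4$-bundle $\xi$. It thus consists of germs of charts
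$$\ell_x\colon(E_s,x)\to(\xi_{b(x)},0),\qquad x\in E_s,$$
given by one continuous germ along the diagonal of $E\times_SE$. By the Kister–Mazur theorem, the space of structures is equivalent to the space of lifts of the tangent map to $B$.

Suppose $\ell^t$ is a homotopy of $\ell$ on an open set, and $\rho\colon E\to[0,1]$ is supported in that set. Then $x\mapsto\ell_x^{t\rho(x)}$ is a homotopy on all of $E$. We call this *cutting off*.

### 2.2 Integrable structures

Let $\theta$ be a vector bundle. "Fibrewise smooth" means smooth on fibres, with all derivatives continuous in the parameters.

Call a $\theta$-structure *integrable* if $\ell_x\ell_{x'}^{-1}(v)$ is smooth in $v$, with all derivatives continuous in $(x,x',v)$, near the locus $x=x'$, $v=0$. The charts $\ell_x$ then define a fibrewise smooth structure on $E$. Integrability is local and can be checked on a finite closed cover of $S$. It is preserved by base change, and by pullback along continuous families of topological open embeddings.

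For a fixed smooth structure, differentiation sends integrable structures to vector bundle maps, with nonempty convex fibres. So manifolds with integrable structures are a model for smooth $\theta$-manifolds. Cutting off preserves integrability when all the $\ell^t$ are integrable and define the same smooth structure.

We will use two further constructions.

**Transport.** In a fibrewise smooth family, a neighbourhood of a compact part of $E_s$ embeds smoothly in $E_{s'}$ for $s'$ near $s$. The embedding is continuous in $(s,s')$ and is the inclusion for $s'=s$. To construct it, embed a neighbourhood of the compact set fibrewise in a Euclidean space and use nearest-point projection.

**Flattening.** Let $\sigma$ be a section of $E$, and let $\ell$ be any $\theta$-structure. Use the charts $\ell_{\sigma(s)}$ as linear coordinates near $\sigma$, and put
$$\ell^t_x(y)=\ell_{(1-t)x}(y-tx).\tag{1}$$
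This is a homotopy of structures near $\sigma$, natural under base change. It runs from $\ell$ to the integrable structure $\ell^1_x(y)=y-x$. If $\ell$ is integrable, then so is the whole homotopy, with the same smooth structure.

### 2.3 Moduli spaces and stabilisation

We model $\mathcal N^\xi(P)$ by a simplicial groupoid. Its $p$-simplices are bundles of compact $\xi$-manifolds over $\Delta^p$, standard near the boundary $P$, whose fibres map 2-connectedly to $B$. Its components are the spaces $\mathcal M^\xi(W,\ell)$. For a vector bundle $\theta$ we take the boundary condition to be integrable, and $\mathcal N^\theta_{\rm sm}(P)$ consists of the integrable families.

Choose a disc $D\subset P\times(0,1)$. Since $B$ is connected, after a homotopy relative to the ends the cylindrical structure is induced on $D$ from a spin structure.

Let $X$ be a closed simply connected spin 4-manifold, assumed smooth in case (S′). Let $\mathsf H(X)$ be the cobordism from $P$ to $P$ obtained by replacing $D$ with $X$ minus a disc, carrying the structure induced by its spin structure. Sliding discs along the cylinder gives
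$$\mathsf H(X)\cup\mathsf H(X')\simeq\mathsf H(X\#X'),\tag{2}$$
meaning isomorphism relative to the boundary after a homotopy of structures. *Stabilisation* is gluing on $\mathsf H=\mathsf H(S^2\times S^2)$. Its structure is admissible in the sense of [GRW], because $S^2\times D^2$ has a unique spin structure.

### 2.4 The Pontryagin–Thom map

For a topological 4-manifold $M$ without boundary, let $C(M)$ be the spectrum of compactly supported maps from $M$ to the sphere spectrum. Atiyah duality gives $C(M)\simeq M^{-TM}$, naturally in spaces of open embeddings. Indeed, both sides are homotopy cosheaves, and they agree $\mathrm{Top}(4)$-equivariantly on $\mathbb R^4$. A $\xi$-structure therefore gives a map $C(M)\to MT\xi$.

For $W$ with boundary $P$, let $M$ be $W$ with an open outer collar. Let $u\colon M\to[0,1]$ equal 1 on $W$ and decrease to 0 in the collar, with compact support. Then $t\mapsto tu \bmod 1$ is a path of compactly supported maps $M\to S^1$. It gives a path in $\Omega^{\infty-1}MT\xi$ from $0$ to a point depending only on $P$.

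Write $\Pi^\xi(P)$ for the space of such paths. Any point of it identifies it with $\Omega^\infty MT\xi$. Gluing on $\mathsf H$ corresponds to concatenation with a fixed loop, which is an equivalence. We obtain
$$\alpha\colon\mathcal N^\xi(P)_\infty\to\Pi^\xi(P),$$
natural in $\xi$. For smooth manifolds Atiyah duality is given by the collapse map, so $\alpha\circ j$ is the usual Pontryagin–Thom map.

### 2.5 Quoted results

**(Q1)** [GRW, Theorems 1.2 and 1.5, with $2n=4$.] Let $\theta$ be a vector bundle over a connected space.

(a) Let $X$ be a smooth $\theta$-cobordism from $Q$ to $Q'$ with $(X,Q)$ 1-connected. Stabilise at the two ends of an arc crossing $X$. Then gluing on $X$ gives a map $\mathcal N^\theta_{\rm sm}(Q)_\infty\to\mathcal N^\theta_{\rm sm}(Q')_\infty$ which is a homology isomorphism for all abelian coefficient systems. Here $Q$ and $Q'$ may be disconnected.

(b) If $\mathcal N^\theta_{\rm sm}(P)\ne\emptyset$, then $\alpha\circ j$ is acyclic.

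**(Q2)** [FQ, §8.2 and Theorem 8.7A.] Connected noncompact 4-manifolds are smoothable. The space $F=\mathrm{Top}(4)/O(4)$ is 2-connected, and $\pi_3F\cong\pi_3(\mathrm{Top}/O)=\mathbb Z/2$. Hence the only obstruction to lifting the tangent map of $W$ to $BO(4)$, relative to the smooth collar, is the Kirby–Siebenmann invariant $\mathrm{ks}(W)\in\mathbb Z/2$. This invariant is additive under connected sum.

**(Q3)** [F.] There is a closed simply connected spin 4-manifold $X_8$ with $\mathrm{ks}(X_8)=1$ and $X_8\#\overline{X_8}\cong\#^8S^2\times S^2$.

**(Q4)** [EK.] Let $K\subset U\subset M$ with $K$ compact and $U$ open. An embedding $U\to M$ sufficiently close to the inclusion agrees on $K$ with a homeomorphism of $M$ supported in $U$. This homeomorphism can be chosen continuously in the embedding, and equal to the identity for the inclusion.

## 3. Smoothing families of open 4-manifolds

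The following is a form of the smoothing theory of open manifolds due to Lashof; see [LT] and [KS, Essay V]. We prove the version we need, using Gromov's compression argument [G, §2.2].

**Proposition 3.1.** *Let $M$ be a connected noncompact 4-manifold with compact boundary. Let $E\to S$ be an $M$-bundle over a compact polyhedron, trivialised near the boundary. Let $\ell$ be a $\theta$-structure on $E$ which is constant and integrable near the boundary, and integrable over a subpolyhedron $S_0$.*

*For every compact $R\subset E$ there is a compactly supported homotopy, fixed over $S_0$ and near the boundary, from $\ell$ to a structure that is integrable near $R$.*

For a compact set $K$ in a 4-manifold, let $\mathrm{Str}(K)$ be the simplicial set of germs of $\theta$-structures along $\Delta^p\times K$. Let $\mathrm{Int}(K)$ consist of the integrable germs. Both are Kan complexes, and both send $K\cup K'$ to the fibre product over $K\cap K'$. Cutting off shows that the restriction maps of $\mathrm{Str}$ are fibrations.

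**Lemma 3.2.** *If $K\subset\mathbb R^4$ is compact and convex, then $\mathrm{Int}(K)\to\mathrm{Str}(K)$ is an equivalence.*

*Proof.* Inclusions of nonempty convex open sets are isotopy equivalences, so we may take $K$ to be a point. Then (1) deforms $\mathrm{Str}(K)$ into $\mathrm{Int}(K)$ while preserving $\mathrm{Int}(K)$. ∎

**Lemma 3.3.** *Let $L\subset K\subset\mathbb R^3\times0$ be compact, and let $S$ be a compact polyhedron. A homotopy $S\times[0,1]\to\mathrm{Int}(L)$ with a given initial lift to $\mathrm{Int}(K)$ can be lifted after inserting finitely many pauses in time.*

*Proof.* We suppress $s\in S$; all choices are uniform in $s$ by compactness. Use coordinates $(x,z)\in\mathbb R^3\times\mathbb R$. Represent the homotopy by integrable structures $\ell^t$ on $O\times(-2\delta,2\delta)$, where $O\supset L$ is open. Let $\Sigma_t$ be the smooth structure defined by $\ell^t$. Choose an open $O'\supset L$ with compact closure in $O$.

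*Claim.* There is $\epsilon>0$ such that, for every $a\in[0,1]$, there is an integrable homotopy $m^t$ on $O\times(-2\delta,2\delta)$, for $a\le t\le\min(a+\epsilon,1)$, with
$$m^a=\ell^a,\qquad m^t=\ell^t\text{ near }\overline{O'}\times0,\qquad m^t=\ell^a\text{ where }|z|>\delta/2 .$$

Fix a compact neighbourhood $K'$ of $\overline{O'}\times0$ in $O\times(-\delta/2,\delta/2)$. For $t$ close to $a$, transport and (Q4) give homeomorphisms $h_t$ supported in $O\times(-\delta/2,\delta/2)$, with $h_a=\mathrm{id}$ and $h_t^*\Sigma_a=\Sigma_t$ on the interior of $K'$.

Choose a cut-off function $\rho$ supported in the interior of $K'$ and equal to 1 near $\overline{O'}\times0$. Put
$$m^t_y=\big((h_\tau^{-1}h_t)^*\ell^\tau\big)_y,\qquad\tau=a+\rho(y)(t-a).$$
For $t-a$ small, $h_\tau^{-1}h_t$ maps the support of $\rho$ into the interior of $K'$. All these charts are then smooth for $h_t^*\Sigma_a$, so $m^t$ is integrable. The three equalities follow from the formula. Compactness of $[0,1]$ makes $\epsilon$ independent of $a$. This proves the claim.

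Now suppose the lift has been constructed up to time $a$. At that time it agrees with $\ell^a$ near $O_1\times0$, for some open $O_1$ with $L\subset O_1\subset O'$. Choose a compact neighbourhood $N$ of $L$ in $O_1$. Choose $\chi\colon\mathbb R^3\to[0,1]$ with compact support in $O_1\setminus L$ and equal to 1 near the frontier of $N$. Put
$$g_u(x,z)=(x,z+u\delta\chi(x)).$$

During a pause, deform the lift near $O_1\times0$ through $g_u^*\ell^a$, for $0\le u\le1$. This is defined because $\ell^a$ is defined for $|z|<2\delta$. It changes nothing near $L$ or away from the support of $\chi$.

Next, as $t$ runs from $a$ to $\min(a+\epsilon,1)$, use $g_1^*m^t$ near $N\times0$. This equals $\ell^t$ near $L$. It is stationary near the frontier of $N$, which $g_1$ moves to height $\delta$. So it extends by the stationary homotopy to a neighbourhood of $K$. Finitely many such steps reach time 1. ∎

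*Proof of Proposition 3.1.* If a map has the lifting property of Lemma 3.3, then its fibres are its homotopy fibres. Indeed, a disc in the homotopy fibre with boundary in the fibre is deformed into the fibre by lifting the paths that define it. The property is also preserved by pullback. Pullbacks along such a map are therefore homotopy pullbacks.

By (Q2), $M$ has a PL triangulation. We may assume that each simplex lies linearly in a chart. For compact $K\supset\partial M$, we now impose the given boundary germ in $\mathrm{Int}(K)$ and $\mathrm{Str}(K)$.

Let $\sigma$ be a simplex of dimension at most 3. Lemma 3.2 applies to $\sigma$, and Lemma 3.3 applies to $\partial\sigma\subset\sigma$. Induction on dimension and on the number of simplices shows that $\mathrm{Int}(K)\simeq\mathrm{Str}(K)$ for every finite subcomplex $K\supset\partial M$ of dimension at most 3.

Every compact subset of $M$ lies in a regular neighbourhood $N$ of such a $K$. To see this, take a large compact connected PL submanifold and collapse it from its frontier, which is nonempty. The neighbourhood systems of $N$ and $K$ are isotopy equivalent. Hence
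$$\mathrm{Int}(N)\simeq\mathrm{Str}(N).\tag{3}$$

Finally, induct on the number of simplices of $S$ outside $S_0$. Let $\Delta$ be a maximal one. Trivialise $E$ over $\Delta$, and choose $N$ with $R|_\Delta\subset\Delta\times N$. By induction, make the structure over $S\setminus\operatorname{int}\Delta$ integrable near $R$ and near $\partial\Delta\times N$. Extend that homotopy over $\Delta$. By (3), deform the germ along $\Delta\times N$ to an integrable one, relative to $\partial\Delta$, and cut off. ∎

## 4. Proof of Theorem B

A *wall* in a two-ended smooth 4-manifold is a closed connected smooth hypersurface which separates the two ends and has both sides simply connected.

Let $A$ be a smooth manifold homeomorphic to $S^3\times\mathbb R$. Some closed connected smooth hypersurface $Y$ separates its ends. For example, take a homologically nontrivial component of a regular level of a smooth approximation to the projection $A\to\mathbb R$.

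**Lemma 4.1.** *If $\pi_1Y$ has $r$ generators and $g\ge2r$, then $A\#g(S^2\times S^2)$ contains a wall.*

*Proof.* Write $A=A_-\cup_YA_+$. By van Kampen's theorem, the free product of the two groups $\pi_1A_\pm/\langle\!\langle\pi_1Y\rangle\!\rangle$ is a quotient of $\pi_1A=1$. So $\pi_1Y$ normally generates each $\pi_1A_\pm$.

Represent its generators by $r$ disjoint circles in the interior of each side. Surgery on these $2r$ circles makes both sides simply connected. In $A$ the circles are null-homotopic, hence smoothly isotopic to an unlink in a disc. With suitable framings, the surgery therefore produces $A\#2r(S^2\times S^2)$. Put any remaining summands on one side. ∎

Let $\mathcal L$ be a coefficient system pulled back along $\alpha$. It is abelian, as are all its further pullbacks. It suffices to prove that $j_*$ is **surjective** on homology with coefficients in $\mathcal L$. Indeed, the case $\mathcal L=\mathbb Z$ then shows that $\mathcal N^\theta_{\rm sm}(P)$ is nonempty. By (Q1b), $(\alpha j)_*$ is an isomorphism, so $j_*$ and $\alpha_*$ are isomorphisms.

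Fix a class $x\in H_*(\mathcal N^\theta(P)_\infty;\mathcal L)$. It is carried by a family $E\to S$ over a compact polyhedron, at some stage $k$ of the telescope. Let $C$ be the cone on $S$, with cone point $c_0$, and put $m=\dim C$.

**Step 1: smoothing outside a small disc.** Attach to $E$ the constant integrable cylinder $P\times[0,1]$. It contains the disc $D$ of §2.3, which we identify with the unit disc. Choose concentric open shells $A_0,\dots,A_m$, ordered from the outside inwards, with disjoint closures in $\{0.3<|y|<0.7\}$. Choose a round disc $D_i\subset A_i$ for each $i$.

Apply Proposition 3.1 to the complement of the centre of $D$ and of the interiors of the $D_i$. This gives a homotopy of the structure on the whole family, fixed near $P$ and near the $D_i$. Its final structure is integrable outside $\{|y|<0.1\}$.

On $D$ this homotopy starts at a constant family. It therefore defines a family $\lambda_c$, $c\in C$, of structures on $D$, with the final structures over $S\subset C$.

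Apply Proposition 3.1 again, now over $C$, with fibre $\{0.2<|y|<0.8\}\setminus\bigcup_i\operatorname{int}D_i$ and with $S_0=S\sqcup\{c_0\}$. After this deformation:

1. $\lambda$ is integrable on $C\times\{0.3<|y|<0.7\}$ and constant near each $D_i$;
2. $\lambda_{c_0}$ is integrable on all of $D$;
3. over $S$, $\lambda$ is the restriction of the final structure on our family.

**Step 2: walls.** For each $c$ and $i$, the smooth manifold $(A_i,\lambda_c)$ contains a hypersurface $Y$ as in Lemma 4.1. By transport, the same $Y$ works for all nearby $c$. Since $C$ is compact, one integer $g$ satisfies the hypothesis of the lemma for all $c$ and $i$.

Replace every $D_i$ by $\#^gS^2\times S^2$ minus a disc, with a fixed integrable structure induced from its spin structure. This turns $D$ into a manifold $Z$ and $A_i$ into $A_i'$. We still write $\lambda_c$ for the structures on $Z$.

It also turns our family into a family $E'\to S$ containing $S\times Z$. The homotopy in Step 1 was fixed near the $D_i$. So by (2), $E'$ is homotopic to the $(m+1)g$-fold stabilisation of $E$. Thus $E'$ carries $x$ at stage $k+(m+1)g$. From now on we start all telescopes at that stage.

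Each $(A_i',\lambda_c)$ contains a wall. By transport and (Q4), it extends over a neighbourhood of $c$ to a trivial family of smoothly bicollared walls, whose sides form topological bundles.

Take the barycentric subdivision of a sufficiently fine triangulation of $C$. Its vertices $v$ have colours $i(v)\in\{0,\dots,m\}$, and adjacent vertices have different colours. Over the star of each $v$, choose such a family of walls $Y_v$ in $A'_{i(v)}$. Let $V_v$ be the bundle of compact regions of $Z$ inside $Y_v$.

The fibres of $V_v$ are simply connected. So is the region between any two walls of different colours. In both cases the region is a union of simply connected pieces along collared 3-spheres.

**Step 3: a homotopy colimit.** For a simplex $\tau$ of $C$, let $U_\tau$ be its open star, which is contractible. Let $v$ be the vertex of $\tau$ with the smallest colour. Let $Y_\tau$ and $V_\tau$ be the restrictions of $Y_v$ and $V_v$ to $U_\tau$. If $\tau'$ is a face of $\tau$, then $U_\tau\subset U_{\tau'}$, and $V_{\tau'}\subset V_\tau$ over $U_\tau$.

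Define $T_\tau$ to be the simplicial groupoid whose $p$-simplices consist of:

- a map $c\colon\Delta^p\to U_\tau$;
- a $p$-simplex $G$ of $\mathcal N^\theta(P)$;
- a germ along $c^*V_\tau$ of a fibrewise open embedding of $\Delta^p\times Z$ in the interior of $G$, which pulls the structure of $G$ back to $c^*\lambda$.

We require that the structure is integrable near $G\setminus\operatorname{int}c^*V_\tau$, and that the fibres of this complement map 2-connectedly to $B$.

Note that if $M\to B$ is 2-connected and $M\subset M'$ is 1-connected, then any extension $M'\to B$ is 2-connected. In particular, this holds when we attach a simply connected manifold along a connected boundary component.

It follows, using property 1, that restricting the embedding defines maps $T_\tau\to T_{\tau'}$. They are functorial in $\tau$. They commute with stabilisation at $P$ and with the forgetful maps to $\mathcal N^\theta(P)$. Put
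$$T=\operatorname{hocolim}_\tau\,(T_\tau)_\infty,\qquad q\colon T\to\mathcal N^\theta(P)_\infty .$$

*The class $x$ lies in the image of $q_*$.* Over $S\cap U_\tau$, consider the family $E'$ with its given copy of $V_\tau$. The complement of $V_\tau$ is integrable by Step 1. Each fibre of this complement is a fibre of $E$ minus a disc, with a simply connected piece attached along $S^3$. So it maps 2-connectedly to $B$.

We thus get compatible maps $S\cap U_\tau\to T_\tau$. They give a map
$$S\simeq\operatorname{hocolim}_\tau(S\cap U_\tau)\to T,$$
whose composite with $q$ classifies $E'$.

**Step 4: the image of $q_*$ lies in the image of $j_*$.** Deleting the interior of $V_\tau$ identifies the fibre of $T_\tau\to U_\tau$ over $c$ with
$$\mathcal N^\theta_{\rm sm}\big(P\sqcup Y_\tau(c)\big).$$
The inverse glues $V_\tau(c)$ back in.

In the trivialised smooth bicollar of $Y_\tau$, varying $c$ changes only the $\theta$-structure, and not the smooth structure. Cutting off therefore shows that $T_\tau\to U_\tau$ is a fibration. As $U_\tau$ is contractible, the inclusion of each fibre is an equivalence.

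On the fibres over $c\in U_\tau$, the map $T_\tau\to T_{\tau'}$ either is the identity or glues on
$$X=V_\tau(c)\setminus\operatorname{int}V_{\tau'}(c).$$
This is a simply connected smooth $\theta$-cobordism between connected 3-manifolds. Apply (Q1a) to $(P\times[0,1])\sqcup X$, with the arc in $P\times[0,1]$. It shows that $(T_\tau)_\infty\to(T_{\tau'})_\infty$ is an isomorphism on $H_*(-;\mathcal L)$.

The groups $H_*((T_\tau)_\infty;\mathcal L)$ therefore form a local system on the poset of simplices of $C$. This poset is contractible. By the spectral sequence of the homotopy colimit, each map $(T_\tau)_\infty\to T$ is an isomorphism on $H_*(-;\mathcal L)$.

Choose $\tau$ with $c_0\in U_\tau$. All of $H_*(T;\mathcal L)$ comes from the fibre of $(T_\tau)_\infty$ over $c_0$. A family in that fibre is integrable outside $V_\tau(c_0)$ by definition, and near $V_\tau(c_0)$ by property 2. So $q$ restricted to that fibre factors through $j$.

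Hence $x$ lies in the image of $j_*$. This proves Theorem B. ∎

## 5. Proof of Theorem A

Let $B_0\to B$ be the fibration pulled back from $BO(4)\to B\mathrm{Top}(4)$. Its fibre is $F$. Put
$$B_p=B_0\times_B\dots\times_BB_0\qquad(p+1\text{ factors}),$$
and let $\xi_p$ be the pullback of $\xi$ to $B_p$. This is a simplicial diagram of tangential structures. Since $F\neq\emptyset$, we have $|B_\bullet|\simeq B$. Thom spectra commute with colimits, so $|MT\xi_\bullet|\simeq MT\xi$.

**Lemma 5.1.** *The map $|\Omega^\infty MT\xi_\bullet|\to\Omega^\infty MT\xi$ is an equivalence onto a union of path components.*

*Proof.* Write $X_p=MT\xi_p$. For $p\ge2$, the $p$ order-preserving surjections $[p]\to[1]$ give a map from a homotopy pushout of $p$ copies of $B_1$,
$$B_1\cup_{B_0}\dots\cup_{B_0}B_1\longrightarrow B_p .\tag{4}$$
Regard it as a map over $B_0$ by the first projection. On fibres it is a map $F\vee\dots\vee F\to F^p$. Its restriction to the $i$-th summand is $y\mapsto(*,\dots,*,y,\dots,y)$, with $i-1$ base points.

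The induced endomorphism of $(\pi_nF)^p$ is triangular with identities on the diagonal, so it is invertible for every $n$. Since $F$ is 2-connected, $\pi_n$ of the wedge is $(\pi_nF)^p$ for $n\le4$. So (4) is 5-connected, and the induced map of Thom spectra is 1-connected.

As $X_0$ is a retract of $X_1$, the homotopy groups of the pushout of spectra are generated by those of the copies of $X_1$. Hence $\pi_qX_p$ is generated by degenerate elements whenever $p\ge2$ and $q<0$.

In the skeletal spectral sequence of $|\tau_{<0}X_\bullet|$, the normalised $E^1_{p,q}$ is therefore concentrated in $p\le1$ and $q\le-1$. So $\pi_i|\tau_{<0}X_\bullet|=0$ for $i\ge1$. It follows that
$$|\tau_{\ge0}X_\bullet|\to|X_\bullet|\simeq MT\xi$$
is bijective on $\pi_i$ for $i\ge1$ and injective on $\pi_0$. Finally, $\Omega^\infty$ commutes with realisations of connective spectra [Lu, Proposition 1.4.3.9]. ∎

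*Proof of Theorem A.* Put $P=\partial W$. The collar of $P$ and the cobordism $\mathsf H$ are smooth, so their $\xi$-structures lift to smooth $\xi_0$-structures. Through the diagonals $B_0\to B_p$ they acquire compatible $\xi_p$-structures. We obtain a map of simplicial spaces
$$\alpha_\bullet\colon\mathcal N^{\xi_\bullet}(P)_\infty\to\Pi^{\xi_\bullet}(P),\tag{5}$$
augmented over the map $\alpha$ for $\xi$.

**The case $\mathrm{ks}(W)=0$.** By (Q2), $\ell$ lifts to $B_0$ relative to $P$. So all spaces in (5) are nonempty. The lift also identifies $\Pi^{\xi_\bullet}(P)$ with $\Omega^\infty MT\xi_\bullet$, compatibly with the augmentation.

The first projection $B_p\to B_0\to BO(4)$ makes $\xi_p$ a vector bundle. It satisfies (S′): the space $B_p$ is connected, and (S) gives a map $B\mathrm{Spin}(4)\to B_0\to B_p$. By Theorem B, each $\alpha_p$ is acyclic. The face maps need not preserve these vector bundle structures, but (5) was defined without them. By the skeletal spectral sequence, $|\alpha_\bullet|$ is acyclic.

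A $\xi_p$-structure is a $\xi$-structure together with $p+1$ lifts to $B_0$. The map $B_p\to B$ is 3-connected, so a map to $B_p$ is 2-connected exactly when its composite to $B$ is. Therefore $\mathcal N^{\xi_\bullet}(P)$ is the homotopy Čech nerve of
$$\mathcal N^{\xi_0}(P)\to\mathcal N^\xi(P).$$
Its realisation is the union of the components that this map hits. By (Q2), these are the components with $\mathrm{ks}=0$.

Realisation commutes with telescopes. By Lemma 5.1, the part of $\mathcal N^\xi(P)_\infty$ with $\mathrm{ks}=0$ thus maps acyclically onto a union of components of $\Omega^\infty MT\xi$. The component containing $(W,\ell)$ is $\operatorname{hocolim}_g\mathcal M^\xi(W_g,\ell_g)$. This proves the first case.

**The case $\mathrm{ks}(W)=1$.** By (S), the cobordisms $\mathsf H(X_8)$ and $\mathsf H(\overline{X_8})$ have $\xi$-structures. By (2) and (Q3), their composite in either order is equivalent to eight copies of $\mathsf H$.

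Glue them alternately to $W$. The even terms of the resulting sequence of moduli spaces compute the stable moduli space of $W$. The odd terms compute that of $W\#X_8$. So these two stable moduli spaces are equivalent, compatibly with $\alpha$ up to translation. As $\mathrm{ks}(W\#X_8)=0$, the first case applies. ∎

*Proof of the Corollary.* The fibre of $\xi$ is a 1-type and $B\mathrm{TopSpin}(4)$ is 2-connected, so (S) holds by obstruction theory.

Up to homotopy, $W_g$ is obtained from its boundary by attaching cells of dimension at least 2. The space of $\xi$-structures relative to the boundary is nonempty, and hence contractible by obstruction theory. So $\mathcal M^\xi(W_g,\ell_g)\simeq B\mathrm{Homeo}_\partial(W_g)$, and Theorem A applies.

By (Q2), $\pi_2B\mathrm{STop}(4)=\mathbb Z/2$, detected by $w_2$. This identifies $B$ when $W$ is simply connected. It also shows that $B\mathrm{TopSpin}(4)\to B\mathrm{STop}(4)$ is a rational equivalence.

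The rational homology of $\Omega_0^\infty MT\xi$ is free graded-commutative on $\pi_{>0}MT\xi\otimes\mathbb Q$. The Thom isomorphism gives $\pi_kMT\xi\otimes\mathbb Q\cong H_{k+4}(B;\mathbb Q)$. ∎

## 6. Proof of Theorem C

In this section the base of a tangential structure is arbitrary. Let $\Psi^\xi_n$ be the simplicial set of families $X\subset\Delta^p\times\mathbb R^n$ of 4-manifolds with $\xi$-structure, closed as subsets and locally flat as families. Translation in a new coordinate makes these spaces into a spectrum $\Psi^\xi$, based at the empty manifold.

For a vector bundle $\theta$, let $\Psi^\theta_{\rm sm}\subset\Psi^\theta$ consist of the *smooth* families: those whose structure is integrable and whose inclusion is a fibrewise smooth embedding. By §2.2, this models the usual spectrum of smooth $\theta$-manifolds.

Gomez-Lopez and Kupers prove their Theorem B, which is our Theorem C for $d\neq4$, in three steps:

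1. an equivalence $B\mathrm{Cob}^{\mathrm{Top},\xi}(d)\simeq\Omega^{\infty-1}\Psi^\xi$;
2. excision in $\xi$, which reduces the problem to trivial bundles;
3. a comparison with the smooth spectrum, whose homotopy type is known.

They use $d\ne4$ only in the smoothing theory of the last step [GK, Remark 1.1]. So it suffices to prove the following.

**Proposition 6.1.** *For every 4-dimensional vector bundle $\theta$, the map $\Psi^\theta_{\rm sm}\to\Psi^\theta$ is a stable equivalence.*

*Proof.* Represent a relative homotopy class at level $n$ by a family $X\subset S\times\mathbb R^n$, with $S=D^k$, which is smooth over an open collar $O$ of $\partial S$. We show that a suspension of this class vanishes.

The set $S'=\{s:(s,0)\in X\}$ is compact. The section $s\mapsto(s,0)$ of $X$ over $S'$ extends to a neighbourhood of $S'$, by Tietze's theorem applied in finitely many submersion charts.

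Apply the flattening homotopy (1) near this section. Multiply its time parameter by a function of $s$ that is 0 on $\partial S$ and 1 near $S\setminus O$. We obtain a homotopy on an open neighbourhood $X'$ of $S'\times0$ in $X$. It ends at an integrable structure and preserves the smooth structure over $O$.

Since $X$ is closed and $S$ is compact, the compact set $X\cap\{|y|\le\epsilon\}$ lies in $X'$ for some $\epsilon>0$. Pull $X$ back along a smooth isotopy of open embeddings $\mathbb R^n\to\mathbb R^n$, from the identity to a diffeomorphism onto the open $\epsilon$-ball. Then perform the homotopy just constructed.

We may now assume that the structure on all of $X$ is integrable. Moreover $X$ is relatively compact in the fibrewise smooth family $X'$. So there is a bounded map $e\colon X\to\mathbb R^r$ which is a fibrewise smooth injective immersion.

Let $i\colon X\to\mathbb R^n$ be the given map. Using a partition of unity, choose a fibrewise smooth map $i'$ with $|i-i'|\le1$ and with $i'=i$ over $\partial S$. For $w\in\mathbb R^r$ and $0\le t\le1$, consider in turn the two homotopies
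$$(i,\;w+te),\qquad\big((1-t)i+ti',\;w+e\big)$$
of maps to $\mathbb R^{n}\times\mathbb R^r$.

These maps are proper and injective over the parameter space. In the first homotopy the first coordinate is locally a flat family of embeddings, and in the second homotopy the second coordinate is. The graph of a continuous map over a locally flat family is locally flat: extend the map locally to the ambient space and shear. So the images are families in $\Psi^\theta_{n+r}$.

Because $e$ is bounded, the images leave every compact set as $w\to\infty$. They therefore extend by the empty manifold at $w=\infty$. The combined homotopy starts at the $r$-fold suspension of $X$, stays smooth over $\partial S$, and ends at a smooth family. Thus all relative stable homotopy groups vanish. ∎
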